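\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\def\ZZ{\mathbb Z}\def\QQ{\mathbb Q}\def\CC{\mathbb C}\def\FF{\mathbb F}
\def\LL{\mathbb L}\def\VV{\mathbb V}
\def\OO{\mathcal O}\def\cL{\mathcal L}\def\cH{\mathcal H}\def\cM{\mathcal M}
\def\cP{\mathcal P}\def\cD{\mathcal D}\def\cS{\mathcal S}
\def\Mel{\mathfrak M}
\def\pH{{}^{p}\!H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\DR}{DR}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{corollaryalpha}[theoremalpha]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{A global Torelli theorem for irregular fibrations}
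\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a minimal surface of general type with $q\ge 3$ is determined by its polarized $H^1$ together with the equivariant Hodge lattice $H^2$ of one abelian \'etale cover, whose exponent depends only on $K^2$ and $\chi$. For $q=1,2$ this is false. In any dimension we show that, if the Albanese map is not surjective, abelian covers reduce the Torelli problem to the fibres of the Albanese--Ueno map. The main tool is a theorem of the fixed part for the Fourier--Mellin transform of a Hodge module.
\end{abstract}

\maketitle
\setlength{\parskip}{.06in}

\section{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n$, and let $a:X\to A=V/\Lambda$ be a non-constant morphism to an abelian variety. A character $\rho$ of $\Lambda$ defines a local system $L_\rho$ on $A$. Generic vanishing theory studies the groups
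\begin{equation}\label{groups}
H^k(X,a^*L_\rho)
\end{equation}
and, for unitary $\rho$, their Hodge components, among which are the groups $H^i(X,K_X\otimes a^*L_\rho)$ defining the canonical support loci. Two basic facts are the following.

\noindent (a) \emph{The dimensions of the groups \eqref{groups} jump along torsion translates of subtori, and the positive-dimensional components of the canonical support loci come from irregular fibrations of $X$} (\cite{GL}, \cite{Si}).

\noindent (b) \emph{The existence of an irregular fibration whose base has non-surjective Albanese map is a topological property} (\cite{Ca91}; see \cite{Be} for fibrations over curves).

Pareschi \cite{Pa} studies the components attached to a given irregular fibration, and asks to what extent such fibrations are determined by the topology or by the derived category of $X$. The jump loci of \eqref{groups} are constant in families, so they say nothing about the moduli of a fibration. In this paper we prove that the moduli are recorded by the Hodge structures of the groups \eqref{groups} at the torsion characters \emph{outside} the jump loci.

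The results are best stated in terms of covers. For $N\ge1$ let $X_N\to X$ be the pullback of the multiplication by $N$ on $A$. It is an \'etale cover with group $G_N=\Lambda/N\Lambda$. Let $a':X'\to A$ be a second pair, with $\dim X'=n$. An \emph{isometry of level $N$} is a $G_N$-equivariant isomorphism of Hodge structures
\[
H^n(X_N,\ZZ)/\text{torsion}\longrightarrow H^n(X'_N,\ZZ)/\text{torsion}
\]
preserving the intersection forms. If $n\ge3$ we fix ample classes on $X$ and $X'$ and require, in addition, that the Lefschetz decompositions be preserved.

There is a canonical choice of $a$. If the Albanese map is not surjective, let $A_X$ be the quotient of $\Alb X$ by the identity component of the stabilizer of the Albanese image. The image of the \emph{Albanese--Ueno map} $X\to A_X$ has positive dimension and finite stabilizer (cf.\ \cite[\S10]{Ue}). If the Albanese map is surjective, let $A_X=\Alb X$. For a minimal surface of general type, $H^1(A_X,\ZZ)\subset H^1(X,\ZZ)$ is polarized by $(\alpha,\beta)\mapsto\alpha\cdot\beta\cdot K_X$.

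\begin{theoremalpha}\label{A}
For each value of $(K^2,\chi)$ there is an integer $N$ with the following property. Let $X$ and $X'$ be minimal surfaces of general type with these invariants. Assume that their Albanese maps are both non-surjective (this is automatic if $q\ge3$), or both onto a simple abelian surface. Then $X\cong X'$ if and only if there are a polarized isomorphism $A_X\cong A_{X'}$ and, with respect to it, an isometry of level $N$.
\end{theoremalpha}

No genericity is assumed, and nothing is assumed about the canonical system or the cotangent bundle. The bound $q\ge3$ is optimal. For $q=1$ and $q=2$ we construct non-isotrivial families whose members admit isometries of every level (Examples \ref{ex2} and \ref{ex1}).

Theorem \ref{A} comes from a statement valid in all dimensions. Let $Z=a(X)$ and $d=\dim Z$. On a dense open subset of $Z$ we have the integral variation of Hodge structure
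\[
\LL=R^{n-d}a_*\ZZ/\text{torsion},
\]
with the intersection form of the fibres. The fibres need not be connected. Define $Z'$ and $\LL'$ in the same way, and write $t_x$ for the translation by $x\in A$.

\begin{theoremalpha}\label{B}
Assume that $Z$ and $Z'$ have finite stabilizers, that $\LL$ and $\LL'$ are non-zero, and that there is an isometry of every level. Then $Z'$ is a translate of $Z$. Moreover there are points $x_j\in A$ with $Z+x_j=Z'$ and, over dense open subsets, orthogonal decompositions and isometries of integral variations of Hodge structure
\[
\LL=\bigoplus_j\LL_j,\qquad \LL'=\bigoplus_j\LL'_j,\qquad \LL_j\cong t_{x_j}^*\LL'_j .
\]
In particular $\LL\cong t_x^*\LL'$ for some $x$ if the stabilizer of $Z$ is trivial, or if $\LL$ is orthogonally indecomposable.
\end{theoremalpha}

No compatibility between the isometries of different levels is required. Thus the Torelli problem for $X$ is reduced to the Torelli problem for the fibres of $a$. For instance:

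\begin{corollaryalpha}\label{C}
In the setting of Theorem \ref{B}, assume that the components of the general fibres of $a$ and $a'$ are points or curves of genus $\ge2$. Then there is a birational map $X\dashrightarrow X'$ covering a translation of $A$.
\end{corollaryalpha}

For simple Albanese varieties the Albanese map is allowed to be surjective.

\begin{theoremalpha}\label{D}
Let $X$ and $X'$ be varieties of general type and maximal Albanese dimension, of the same dimension, with $\Alb X=\Alb X'$ simple. If there is an isometry of every level, then $X$ and $X'$ are birational.
\end{theoremalpha}

Without covers, Torelli theorems often fail for surfaces of general type, even infinitesimally (\cite{Ca84}, \cite{BC}). The closest positive results we know of are the infinitesimal theorem of Reider for a class of irregular surfaces \cite{Re}, and the study by Bauer and Catanese of global Torelli for surfaces isogenous to a product \cite{BC}. The idea of using the periods of an \'etale cover goes back to Enriques surfaces \cite{Ho}; see \cite{FNWZ} for a recent generic Torelli theorem of this kind. Reconstruction theorems of a similar flavour, from different data, were proved by Topaz for function fields \cite{To} and by Booher and Voloch for curves over finite fields \cite{BV}.

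The proof has three parts. A compactness argument turns the isometries of finite level into one isometry $\varphi(\rho)$ depending algebraically on $\rho$. Then $\varphi$ is viewed as a compactly supported Hodge class of a convolution product on the Stein manifold $V$, and we show that such a class is supported at finitely many points. This is our theorem of the fixed part. It implies that $\varphi$ is a finite sum of translates of morphisms of Hodge modules. Finally, generic vanishing with finite coefficients shows that these morphisms are integral. The convolution formalism is that of Gabber--Loeser and Kr\"amer--Weissauer (\cite{GaL}, \cite{KW}). Working on the Stein manifold $V$ is an idea of Bhatt--Schnell--Scholze \cite{BSS}. The Hodge-theoretic input is the M-regularity theorem of \cite{PPS}, which underlies the Chen--Jiang decomposition. The integer $N$ of Theorem \ref{A} comes from a noetherian argument and is not effective.

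Section 2 collects background material. The theorem of the fixed part is proved in \S3, and the compactness argument is given in \S4. Theorems \ref{B} and \ref{D} and Corollary \ref{C} are proved in \S5. Theorem \ref{A} and the examples are in \S6.

\section{Background material: Fourier--Mellin transform and Hodge modules}

Let $g=\dim A$ and let $\pi:V\to A$ be the projection. We put $R=\ZZ[\Lambda]$ and $T=\Hom(\Lambda,\CC^*)$, and we denote by $T_u\subset T$ the group of unitary characters. The sheaf $\cL=\pi_!\ZZ$ is a rank one local system of $R$-modules, and $L_\rho$ is its specialization at $\rho$. For a complex $K$ on $A$ (always algebraically constructible) we have
\[
H^i(A,K\otimes\cL)=H^i_c(V,\pi^*K).
\]
The image of a class $v$ of this group in $H^i(A,K\otimes L_\rho)$ is denoted by $v(\rho)$.

\subsection{Generic vanishing}
Let $k$ be $\QQ$ or $\FF_\ell$, and let $k(\Lambda)$ be the fraction field of $k[\Lambda]$.

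\begin{theorem}[{\cite{KW}, \cite{Sc}, \cite[Theorems 1.1 and 1.3]{BSS}}]\label{gv}
Let $P$ be a perverse sheaf on $A$ with coefficients in $k$.

\noindent (a) For $i\ne0$ the $k[\Lambda]$-module $H^i(A,P\otimes\cL)$ is torsion.

\noindent (b) If $k=\QQ$, the characters $\rho$ such that $H^i(A,P\otimes L_\rho)\ne0$ for some $i\ne0$ form a closed subset of $T$ of codimension $\ge2$.
\end{theorem}

We put $\Mel(K)=H^0(A,K\otimes\cL)\otimes_{k[\Lambda]}k(\Lambda)$. By (a), $\Mel(K)=\Mel(\pH^0K)$, the functor $\Mel$ is exact on perverse sheaves, and $\dim\Mel(P)=\chi(A,P)$. A perverse sheaf is \emph{negligible} if $\Mel(P)=0$. Subquotients and extensions of negligible sheaves are negligible.

\begin{lemma}\label{negl}
Let $P$ be negligible. Then every component of its support has a positive-dimensional stabilizer. If $A$ is simple, then $P[-g]$ is a local system on $A$.
\end{lemma}

\begin{proof}
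Write the characteristic cycle of $P$ as $\sum m_Y[T^*_YA]$. For any field of coefficients, $m_Y$ is the dimension of the normal Morse group of $P$ along $Y$. So $m_Y\ge0$, and $m_Y>0$ when $Y$ is a component of the support. By the index formula \cite{FK}, which depends only on the underlying constructible function, $\chi(A,P)=\sum m_Y\deg\gamma_Y$, where $\gamma_Y:T^*_YA\to V^*$ is the Gauss map. Its degree is non-negative, and it vanishes only if $Y$ is stable under a non-zero abelian subvariety \cite{We}. This proves the first assertion. If $A$ is simple, only $Y=A$ can occur, so $P$ is locally constant.
\end{proof}

\subsection{Convolution}
Let $K*K'$ be the direct image of $K\boxtimes K'$ under the addition of $A$. This makes $D^b_c(A,k)$ a rigid tensor category, in which the dual $K^\vee$ is the pullback by $-1$ of the Verdier dual. By the K\"unneth formula, cohomology twisted by a character is a tensor functor (see \cite{KW}; these formal facts hold for any field of coefficients). In particular, for perverse sheaves $P$ and $P'$,
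\begin{equation}\label{hom}
\Mel(P^\vee*P')=\Hom_{k(\Lambda)}(\Mel(P),\Mel(P')).
\end{equation}

For $w\in V$ we write $t_w$ for the translation by $\pi(w)$, and $\delta_w$ for the skyscraper sheaf at $\pi(w)$. The point $w$ gives a generator $[w]$ of the stalk $\cL_{\pi(w)}$, hence of $\Mel(\delta_w)$, and $[w+\lambda]=\lambda\cdot[w]$ for $\lambda\in\Lambda$. Translation by $w$ on $V$ identifies $\Mel(P)$ with $\Mel(t_{w*}P)$. So a morphism $\psi:t_{w*}P=\delta_w*P\to P'$ induces a map
\[
\psi^{[w]}:\Mel(P)\to\Mel(P').
\]
By rigidity, $\psi$ is the same thing as a morphism $\delta_w\to P^\vee*P'$. Under \eqref{hom}, $\psi^{[w]}$ is the image of $[w]$.

\begin{lemma}\label{indep}
Let $\psi_w:t_{w*}P\to P'$ be morphisms of perverse sheaves over $k$, indexed by a finite subset of $V$. If $\sum_w\psi_w^{[w]}=0$, then every $\psi_w$ has negligible image.
\end{lemma}

\begin{proof}
Let $Q=\pH^0(P^\vee*P')$, and let $\bar\psi_w:\delta_w\to Q$ be induced by $\psi_w$. The sheaves $\delta_x$, $x\in A$, are absolutely simple and pairwise non-isomorphic. So $\bigoplus_x\Hom(\delta_x,Q)\otimes_k\delta_x\to Q$ is injective, and it remains injective after applying $\Mel$. For fixed $x$ the elements $[w]\in\Mel(\delta_x)$, $w\in\pi^{-1}(x)$, are linearly independent over $k$. Hence all the $\bar\psi_w$ vanish. Therefore $\psi_w^{[w]}=0$, and we conclude by the exactness of $\Mel$.
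\end{proof}

\subsection{Hodge modules}
By a Hodge module we mean a polarizable pure Hodge module with rational coefficients (\cite{Sa1}, \cite{Sa2}). We use the same letter for the underlying perverse sheaf, which is semisimple. Its isotypic components are Hodge submodules. Hence a Hodge module $P$ is canonically the direct sum of a negligible one and of a \emph{clean} one $P^c$, that is, one without non-zero negligible summands. If $\rho^N=1$, then $H^0(A,P\otimes L_\rho)$ is an eigenspace of the cohomology of the pullback of $P$ by the multiplication by $N$, so it has a Hodge decomposition. The K\"unneth and duality isomorphisms respect these decompositions.

\begin{theorem}[\cite{Sa1}, \cite{Sa3}, \cite{PPS}]\label{pps}
The complexification of a Hodge module on $A$ is a direct sum of polarizable complex Hodge modules whose perverse sheaves are simple. Let $Q$ be such a simple object and let $e$ be the dimension of its support. Let $(i_0,j_0)$ be the Hodge type with largest first index in its generic variation of Hodge structure. Let $S$ be the first non-zero step of the Hodge filtration on its right $\cD$-module.

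\noindent (a) For $\rho$ torsion, the sections of $S\otimes L_\rho$ define classes of type $(e+i_0,j_0)$ in $H^0(A,Q\otimes L_\rho)$.

\noindent (b) If $\chi(A,Q)>0$, then $S$ is M-regular. In particular, for general $\alpha\in\mathrm{Pic}^0A$ the sheaf $S\otimes\alpha$ has non-zero sections and no higher cohomology.
\end{theorem}

Assertion (a) says that $S$, which is torsion-free on the support, is also the first non-zero step of the filtered de Rham complex. For (b) see \cite[Lemma 15.1]{PPS}, and \cite[\S2]{Pa} for the stated consequence of M-regularity.

\section{A theorem of the fixed part}

\begin{theorem}\label{fixed}
Let $Q$ be a Hodge module on $A$ having no non-zero summand with finite support, and let $v\in H^0_c(V,\pi^*Q)\otimes\CC$. Assume that $v(\rho)$ has a fixed Hodge type $(p,q)$ for all torsion $\rho$ in a non-empty Zariski open subset of $T$. Then $v(\rho)=0$ for general $\rho$.
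\end{theorem}

\begin{proof}
We may replace $Q$ by a simple complex summand, whose support has dimension $e>0$. We may also assume that $\chi(A,Q)>0$, since otherwise the general twist has no cohomology. Let $Q^*$ be the Verdier dual of $Q$, let $\cM$ be its filtered right $\cD$-module, and let $S\subset\cM$ be the first non-zero step. We use the same letters for the pullbacks to $V$.

Let $(i_0,j_0)$ and $(i_1,j_1)$ be the types with largest and smallest first index in the generic variation of $Q^*$. Theorem \ref{pps}(a) produces classes of type $(e+i_0,j_0)$ in the twisted cohomology of $Q^*$. The same statement for the complex conjugate of $Q^*$ produces, after conjugating back, classes of type $(i_1,e+j_1)$. Since $e>0$, these two types are different, so at least one of them is not $(-p,-q)$. Replacing $Q$ and $v$ by their conjugates if necessary, we obtain:
\begin{equation}\label{orth}
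\text{$v(\sigma^{-1})$ annihilates $H^0(A,S\otimes L_\sigma)$ for general torsion $\sigma$.}
\end{equation}
We will deduce that $v=0$.

Choose an open ball $B\subset V$ such that $v$ comes from a class $v_B\in H^0_c(B,Q)$. This space is dual to the finite-dimensional space $H^0(B,Q^*)$. For $m\gg0$ the inclusion $F_m\DR(\cM)\to\DR(\cM)$ is a quasi-isomorphism. So, by Cartan's Theorem B, $H^0(B,Q^*)$ is the cokernel of
\begin{equation}\label{coker}
F_{m-1}\cM(B)^{\oplus g}\longrightarrow F_m\cM(B),\qquad (s_1,\dots,s_g)\mapsto\sum_j s_j\partial_j .
\end{equation}
A continuous map of Fr\'echet spaces with finite-dimensional cokernel has closed image. Therefore $v_B$ defines a \emph{continuous} linear form $\mu$ on $S(B)$. A section $s$ of $S\otimes L_\sigma$ on $A$ is a quasi-periodic section of $S$ on $V$, and $\mu(s)$ is the pairing of its class with $v(\sigma^{-1})$.

Fix a general torsion character $\rho$. By Theorem \ref{pps}(b) and base change, the spaces $H^0(A,S\otimes L_\sigma)$ form a non-zero holomorphic vector bundle on a neighbourhood of $\rho$ in $T$. If $s_\sigma$ is a holomorphic section of this bundle, then $\mu(s_\sigma)$ is a holomorphic function of $\sigma$. By \eqref{orth} it vanishes on $T_u$ near $\rho$. Since $T_u$ is totally real of maximal dimension, it vanishes identically. Hence $\mu$ annihilates $H^0(A,S\otimes L_\sigma)$ for all $\sigma\in T$ near $\rho$.

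Now fix $0\ne s\in H^0(A,S\otimes L_\rho)$. For a small linear form $\xi\in V^*$, the section $s\exp(\xi)$ is quasi-periodic for a character near $\rho$. So $\mu(s\exp(\xi))=0$. Differentiating at $\xi=0$, we get $\mu(sf)=0$ for every polynomial $f$, and by continuity for every $f\in\OO(B)$.

It remains to see that the classes of the sections $sf$ fill $H^0(B,Q^*)$. The $\cD$-module $\cM\otimes L_\rho$ on $A$ is simple, so it is generated by $s$. Therefore $F_m\cM\subset s\cdot F_r\cD$ for some $r$. By Theorem B again, every element of $F_m\cM(B)$ has the form $sD$, with $D$ a differential operator of order $\le r$ on $B$. Write $D=f+\sum_jD_j\partial_j$ with $f\in\OO(B)$. By \eqref{coker}, applied with a larger $m$, the sections $sD$ and $sf$ have the same class. Thus $v_B$ annihilates $H^0(B,Q^*)$, and $v_B=0$.
\end{proof}

By Theorem \ref{gv}(b), the spaces $H^0(A,P\otimes L_\rho)$ form an algebraic vector bundle $\cH(P)$ outside a subset of $T$ of codimension $\ge2$. It is defined over $\QQ$, and its generic fibre is $\Mel(P)$.

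\begin{theorem}\label{full}
Let $P$ and $P'$ be clean Hodge modules of the same weight. Let $\varphi:\cH(P)\to\cH(P')$ be a morphism, defined over $\QQ$ and regular outside a subset of codimension $\ge2$, which preserves the Hodge decompositions at the torsion characters. Then
\[
\varphi=\sum_{w\in V}\psi_w^{[w]}
\]
for a unique family of morphisms of perverse sheaves $\psi_w:t_{w*}P\to P'$, almost all zero. These are morphisms of Hodge modules.
\end{theorem}

\begin{proof}
Uniqueness follows from Lemma \ref{indep}, because $P'$ is clean. The Hodge module $Q=\pH^0(P^\vee*P')$ has weight $0$. Outside a subset of codimension $\ge2$ we have $\cH(Q)=\mathcal{H}om(\cH(P),\cH(P'))$, and $\varphi$ is a section of this bundle, of type $(0,0)$ at the torsion characters. Write
\[
Q=Q_1\oplus\bigoplus_{x\in A}E_x\otimes\delta_x,
\]
where the $E_x$ are Hodge structures and $Q_1$ has no summand with finite support. After clearing denominators, Theorem \ref{fixed} shows that the component of $\varphi$ in $\cH(Q_1)$ is zero. So $\varphi$ is a rational section of the free $\QQ[\Lambda]$-module $\bigoplus_xE_x\otimes\cL_x$. It is regular in codimension one, hence regular. Thus $\varphi=\sum_w c_w\otimes[w]$, a finite sum with $c_w\in E_{\pi(w)}$.

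Since the torsion characters are Zariski dense, each $c_w$ has type $(0,0)$. By the decomposition theorem it lifts to a morphism $\delta_w\to P^\vee*P'$ in the derived category of mixed Hodge modules. The adjoint morphism $t_{w*}P\to P'$ is the required $\psi_w$.
\end{proof}

\section{From finite covers to the character torus}

Let $a:X\to A$ and $a':X'\to A$ be as in the Introduction. Objects attached to $X'$ carry a prime. We put
\[
P=\pH^0(Ra_*\QQ[n]),\qquad H_\rho=H^n(X,a^*L_\rho),\qquad M=H^n(X,a^*\cL)=H^n_c(\widetilde X,\ZZ),
\]
where $\widetilde X=X\times_AV$. The $R$-module $M$ is finitely generated.

Let $U\subset T$ be the open set where all the groups \eqref{groups}, for both $X$ and $X'$, have their generic dimension. It is defined over $\QQ$ and stable under inversion. By the decomposition theorem and Theorem \ref{gv}(b), its complement has codimension $\ge2$, and
\begin{equation}\label{leray}
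H^{n+j}(X,a^*L_\rho)=H^0\big(A,\pH^j(Ra_*\QQ[n])\otimes L_\rho\big)\qquad\text{for }\rho\in U .
\end{equation}
On $U$ the module $M$ defines the vector bundle $\cH=\cH(P)$, with fibres $H_\rho$.

Poincar\'e duality pairs $H_\rho$ with $H_{\rho^{-1}}$. For $\gamma,\gamma_1\in M$, the pairing of $\gamma(\rho)$ with $\gamma_1(\rho^{-1})$ is the value at $\rho$ of
\[
\langle\gamma,\gamma_1\rangle=\sum_{\lambda\in\Lambda}(\gamma\cdot\lambda\gamma_1)\,\lambda\in R .
\]
The same formula defines a pairing $\langle\ ,\ \rangle_N$ on $H^n(X_N,\QQ)$ with values in $\QQ[G_N]$. We denote by $\gamma_N\in H^n(X_N,\QQ)$ the direct image of $\gamma$. Its components in $H^n(X_N,\CC)=\bigoplus_{\rho^N=1}H_\rho$ are the classes $\gamma(\rho)$.

Let $h$ be the ample class of $X$ (any ample class, if $n\le2$). Let $J$ act as $(-1)^r$ on the Lefschetz summand $h^r\cdot\mathrm{Prim}^{n-2r}$ of the middle cohomology, and let $C$ be the Weil operator. For a K\"ahler metric in the class $h$, the Hodge star on harmonic $n$-forms is $\pm JC$, with a sign depending only on $n$. Hence \emph{a Hodge isometry commuting with $J$ preserves the $L^2$ norms of harmonic forms}. If $n\le2$, then $J=1$ on $H_\rho$ for $\rho\in U$, because $H^0(X,a^*L_\rho)=0$.

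Let $I\subset R$ be the ideal of $T\smallsetminus U$, and let $M_0=IM$. The ideal $I$ is contained in no prime of height one, since $R/I$ is torsion-free and $T\smallsetminus U$ has codimension $\ge2$. The classes $\gamma(\rho)$, $\gamma\in M_0$, span $H_\rho$ if $\rho\in U$ and vanish otherwise. So the classes $\gamma_N$, $\gamma\in M_0$, form a lattice $M_{0,N}$ in the rational Hodge substructure $H_N\subset H^n(X_N,\QQ)$ defined by
\[
H_N\otimes\CC=\bigoplus_{\rho\in U,\ \rho^N=1}H_\rho .
\]

A \emph{weak isometry of level $N$} is an equivariant Hodge isometry $\varphi_N:H_N\to H'_N$, commuting with $J$, such that
\[
\langle\varphi_N\gamma_N,\gamma'_N\rangle_N\in\ZZ[G_N]\qquad\text{for all }\gamma\in M_0,\ \gamma'\in M'_0 .
\]
An isometry of level $N$ restricts to a weak one. The advantage of this notion is that \emph{if $N$ divides $N_1$, a weak isometry of level $N_1$ induces one of level $N$}. Indeed, keep the components with $\rho^N=1$. Evaluating at these characters shows that the new pairings are the images of the old ones under $\ZZ[G_{N_1}]\to\ZZ[G_N]$.

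\begin{proposition}\label{interp}
Assume that there is a weak isometry of every level. Then there is an isomorphism of algebraic vector bundles $\varphi:\cH\to\cH'$ on $U$, defined over $\QQ$, such that:

\noindent (a) $\varphi$ preserves the Poincar\'e pairings;

\noindent (b) for $\rho\in U\cap T_u$, $\varphi(\rho)$ preserves the Hodge decompositions and commutes with $J$;

\noindent (c) $\langle\varphi\gamma,\gamma'\rangle\in R$ for all $\gamma\in M_0$ and $\gamma'\in M'_0$.
\end{proposition}

\begin{proof}
Choose finite sets of generators $\gamma_i$ of $M_0$ and $\gamma'_j$ of $M'_0$. Represent them by closed forms $\omega_i$ and $\omega'_j$ with compact support on $\widetilde X$ and $\widetilde X'$. Given a weak isometry $\varphi_N$, consider the matrix
\[
B_N=\big(\langle\varphi_N\gamma_{i,N},\gamma'_{j,N}\rangle_N\big)_{i,j}
\]
with entries in $\ZZ[G_N]$.

We first bound $B_N$ independently of $N$, using metrics pulled back from $X$ and $X'$. The $\Lambda$-translates of a compact set overlap boundedly. So the direct image of $\omega_i$ on $X_N$ has bounded norm. Hence the harmonic representative $\eta$ of $\varphi_N\gamma_{i,N}$ has bounded norm too. For the same reason, the Cauchy--Schwarz inequality gives
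\[
\sum_{\lambda\in G_N}\Big|\int_{\widetilde X'}\eta\wedge\lambda\omega'_j\Big|^2\le c\,\|\omega'_j\|^2\,\|\eta\|^2_{X'_N},
\]
with $c$ independent of $N$. The integrals on the left are the coefficients of the entry $(i,j)$ of $B_N$, and they are integers. So they are bounded, and a bounded number of them are non-zero.

Therefore, along a subsequence of the factorials, $B_N=\sum_{l=1}^rb_l\lambda_{l,N}$, with fixed integral matrices $b_l$ and with $\lambda_{l,N}\in G_N$. Passing to a further subsequence, $\lambda_{l,N}$ converges to an element $\lambda_l$ of the profinite completion $\widehat\Lambda$. Let $\Lambda_1\subset\widehat\Lambda$ be the group generated by $\Lambda$ and the $\lambda_l$, and let $B_\infty=\sum_lb_l\lambda_l$, a matrix over $\ZZ[\Lambda_1]$.

Let $\Theta$ be the open set of unitary characters $\theta$ of $\Lambda_1$ whose restriction $\rho$ to $\Lambda$ lies in $U$. Call $\theta\in\Theta$ \emph{good} if there is a Hodge isometry $f:H_\rho\to H'_\rho$, commuting with $J$, such that
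\[
\Big(\int_{X'}f(\gamma_i(\rho))\wedge\overline{\gamma'_j(\rho)}\Big)_{i,j}=\theta(B_\infty).
\]
The spaces of harmonic forms have constant dimension on $U\cap T_u$, so they vary continuously, together with their decompositions and norms. Since $f$ is unitary, the good characters form a closed subset of $\Theta$. On the other hand, every torsion character of $\Lambda$ extends continuously to $\widehat\Lambda$. The characters of $\Lambda_1$ obtained in this way form a group which separates points, so they are dense in $\Hom(\Lambda_1,S^1)$. Those lying in $\Theta$ are good: take for $f$ a component of $\varphi_N$, with $N$ large. Hence every $\theta\in\Theta$ is good.

The group $\widehat\Lambda/\Lambda$ is torsion-free, so there is a retraction $\kappa:\Lambda_1\to\Lambda$. Let $B=\kappa(B_\infty)$, a matrix over $R$. Taking $\theta=\rho\circ\kappa$, we get for every $\rho\in U\cap T_u$ an isometry $\varphi(\rho)$ as in (b), with matrix $\rho(B)$. The set $U\cap T_u$ is Zariski dense. So the rows and columns of $B$ satisfy all the linear relations which hold locally among the sections $\gamma_i(\rho)$ and $\gamma'_j(\rho^{-1})$. Thus $B$ defines an algebraic pairing between $H_\rho$ and $H'_{\rho^{-1}}$, that is, a morphism $\varphi:\cH\to\cH'$ over $\QQ$. It satisfies (b) and (c) by construction and (a) by density. By (a) it is an isomorphism.
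\end{proof}

\section{Proof of Theorems \ref{B} and \ref{D}}

In this section we only assume that there is a \emph{weak} isometry of every level. Let $\varphi$ be given by Proposition \ref{interp}. Since $\cH(P)=\cH(P^c)$, Theorem \ref{full} gives
\begin{equation}\label{expansion}
\varphi=\sum_w\psi_w^{[w]},\qquad \psi_w:t_{w*}P^c\to P'^c .
\end{equation}
We extend $\psi_w$ by zero to the negligible part of $P$.

The self-duality of $P$ induces the Poincar\'e pairing of $\cH$. Over a dense open subset of $Z$ we have $P=\LL_\QQ[d]$, and there the self-duality is the intersection form of the fibres, up to a sign depending only on $n$ and $d$. Let $\psi_w^\dagger:t_{-w*}P'^c\to P^c$ be the adjoint of $\psi_w$. The pairings on compactly supported cohomology are compatible with translations of $V$. So Proposition \ref{interp}(a) says that $\varphi^{-1}=\sum_w(\psi_w^\dagger)^{[-w]}$. We expand $\varphi^{-1}\varphi$ and $\varphi\varphi^{-1}$ and use the uniqueness in Theorem \ref{full}. The terms of index $0\in V$ give, omitting translations from the notation,
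\begin{equation}\label{parseval}
\sum_w\psi_w^\dagger\psi_w=\mathrm{id}_{P^c},\qquad \sum_w\psi_w\psi_w^\dagger=\mathrm{id}_{P'^c}.
\end{equation}

By \eqref{leray}, the Lefschetz decomposition of $H_\rho$ is induced by the relative Lefschetz decomposition of $P$. So $J$ comes from an involution of $P$, which restricts to the operator $J$ of the general fibre. By uniqueness again, \emph{every $\psi_w$ commutes with $J$}.

Next we study integrality. Fix a prime $\ell$. Perverse sheaves with coefficients in $\ZZ_{(\ell)}$ form a noetherian abelian category (see \cite{BBD}). Let $\cP$ be the quotient of $\pH^0(Ra_*\ZZ_{(\ell)}[n])$ by its maximal torsion subobject. Then $\cP\otimes\QQ=P$, and $\cP=\LL\otimes\ZZ_{(\ell)}[d]$ generically on $Z$.

\begin{claim}\label{integral}
There is a subobject $\cP_\infty\subset\cP$ such that $\cP/\cP_\infty$ is a finite iterated extension of negligible perverse sheaves over $\FF_\ell$, and every $\psi_w$ comes from a morphism $t_{w*}\cP_\infty\to\cP'$.
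\end{claim}

\begin{proof}
Let $O$ be the localization of $R$ at the prime ideal $\ell R$. It is a discrete valuation ring with residue field $\FF_\ell(\Lambda)$. Let $\mathcal Q$ be a perverse sheaf over $\ZZ_{(\ell)}$, and consider the complex $R\Gamma(A,\mathcal Q\otimes\cL)\otimes_RO$. If $\mathcal Q$ is torsion-free, then $\mathcal Q/\ell$ is perverse over $\FF_\ell$. By Theorem \ref{gv}(a) the derived reduction of our complex modulo $\ell$ lies in degree $0$, so the complex is a free $O$-module in degree $0$. If $\mathcal Q$ is torsion, the complex lies in degree $0$ by Theorem \ref{gv}(a) and d\'evissage. So we obtain an exact functor $\Mel_O$, and
\[
\Mel_O(\cP)=(M\otimes_RO)/\text{torsion}.
\]
This lattice is unimodular, by Poincar\'e duality with coefficients in the principal ring $O$. Since $IO=O$, Proposition \ref{interp}(c) shows that $\varphi$ maps $\Mel_O(\cP)$ into $\Mel_O(\cP')$.

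Choose $m\ge0$ such that all the $\ell^m\psi_w$ come from morphisms $t_{w*}\cP\to\cP'$. We construct subobjects $\cP=\cP_0\supset\dots\supset\cP_m$, whose successive quotients are negligible sheaves over $\FF_\ell$, such that $\ell^{m-j}\psi_w$ comes from a morphism $\theta_w:t_{w*}\cP_j\to\cP'$ for every $w$. Suppose that $\cP_j$ is given, with $j<m$. Then $\Mel_O(\cP_j)=\Mel_O(\cP)$, and $\sum_w\theta_w^{[w]}=\ell^{m-j}\varphi$ vanishes modulo $\ell$. By Lemma \ref{indep} for $k=\FF_\ell$, each of the maps $\cP_j\to t_w^*(\cP'/\ell)$ induced by the $\theta_w$ has negligible image. Let $\cP_{j+1}$ be the intersection of their kernels. On $\cP_{j+1}$ each $\theta_w$ takes values in $\ell\cP'$, so it can be divided by $\ell$. Finally take $\cP_\infty=\cP_m$.
\end{proof}

We will also use an elementary remark of Kronecker type.

\begin{lemma}\label{proj}
Let $e_1,\dots,e_r$ be endomorphisms of a lattice which are self-adjoint and positive semi-definite for some Euclidean metric, with $\sum e_j=1$. Then they are mutually orthogonal projectors.
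\end{lemma}

\begin{proof}
The eigenvalues of $e_j$ lie in $[0,1]$, and the product of the non-zero ones is an integer. So they are $0$ or $1$. Orthogonal projectors with sum $1$ are mutually orthogonal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $P_Z$ be the summand of $P$ with strict support $Z$. It is the intersection complex of $\LL_\QQ$, so it is non-zero, and it is clean by Lemma \ref{negl}. Since $\varphi$ is injective, some $\psi_w$ is non-zero on $t_{w*}P_Z$. Hence $Z+\pi(w)\subset Z'$. By symmetry $\dim Z=\dim Z'$, so $Z'$ is a translate of $Z$.

There are no non-zero morphisms between summands with different strict supports. So, when \eqref{parseval} is restricted to general points of $Z$ and $Z'$, only the indices $w$ with $Z+\pi(w)=Z'$ contribute. For these we get morphisms of variations of Hodge structure $\psi_w:\LL_\QQ\to t_w^*\LL'_\QQ$. By Lemma \ref{negl}, the quotient $\cP/\cP_\infty$ of Claim \ref{integral} is supported on a proper subset of $Z$. Since $\ell$ is arbitrary, $\psi_w$ maps $\LL$ into $t_w^*\LL'$. The lattices $\LL$ and $\LL'$ are unimodular, so $\psi_w^\dagger$ is integral as well.

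As $\psi_w$ commutes with $J$ and $C$, the map $\psi_w^\dagger$ is also its adjoint for the Hodge metrics of the fibres. By \eqref{parseval} and Lemma \ref{proj}, the endomorphisms $e_w=\psi_w^\dagger\psi_w$ are mutually orthogonal projectors of $\LL$. The same holds for the endomorphisms $e'_w=\psi_w\psi_w^\dagger$ of $\LL'$. Then $\psi_w$ is an isometry of $e_w\LL$ onto $t_w^*(e'_w\LL')$, with inverse $\psi_w^\dagger$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Since $X$ is irreducible, the monodromy permutes transitively the components of a general fibre of $a$. By Theorem \ref{B} the general fibres of $a$ and $a'$ have the same dimension.

If they are finite, the points of a fibre form an orthonormal basis of the stalk of $\LL$. Any orthogonal summand of the stalk is spanned by a part of this basis. So $\LL$ is orthogonally indecomposable, and $\LL\cong t_x^*\LL'$ for some $x$. The vectors of norm one, modulo sign, recover the covering $X\to Z$ over a dense open set.

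If they are curves, the stalk of $\LL$ corresponds to the product of the Jacobians of the components. These are the irreducible factors of this principally polarized abelian variety, and any orthogonal summand is a product of some of them \cite[Corollary 3.23]{CG}. Again $\LL$ is orthogonally indecomposable, and $\LL\cong t_x^*\LL'$. This isometry permutes the irreducible factors. So it identifies the bases of the two Stein factorizations over a dense open set $Y$, and it gives a flat family of polarized isomorphisms $f_y$ between the Jacobians of the fibres over $y\in Y$.

Shrinking $Y$, we may assume that the finite unramified $Y$-scheme $\mathrm{Isom}_Y(X,X')$ is \'etale, and that the fibres are all hyperelliptic or all non-hyperelliptic. By the precise Torelli theorem \cite[Theorem 12.1]{Mi}, exactly one isomorphism of the fibres induces $f_y$ in the first case, and exactly one induces $\pm f_y$ in the second. These isomorphisms form an open and closed subset of $\mathrm{Isom}_Y(X,X')$, hence a section. This is the required birational map.
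\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
If $n<g$, the Albanese images have finite stabilizers and Corollary \ref{C} applies. Assume that $n=g$. Then $a$ has degree $r\ge2$, and $\LL$ is the permutation lattice of a covering of an open set $A^\circ\subset A$. Let $\VV\subset\LL$ be the kernel of the sum of the coordinates. Its stalk is the root lattice $A_{r-1}$.

Since $\pi_1(X)\to\pi_1(A)$ is surjective, the kernel $\Gamma$ of $\pi_1(A^\circ)\to\pi_1(A)$ acts transitively on the fibre. Hence $\VV$ is spanned by the elements $\gamma u-u$, with $\gamma\in\Gamma$ and $u\in\LL$, and $\VV$ has no $\Gamma$-invariants. By Lemma \ref{negl}, the summand of $P^c$ with strict support $A$ is the intersection complex of $\VV_\QQ$. By the same lemma, $\cP/\cP_\infty$ is a shifted local system on $A$, so $\Gamma$ acts trivially on its stalk. Therefore the general stalk of $\cP_\infty$ contains that of $\VV$. As $\ell$ is arbitrary, Claim \ref{integral} gives
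\[
\psi_w(\VV)\subset t_w^*(\LL'\cap\VV'_\QQ)=t_w^*\VV'.
\]
The map $\varphi^{-1}$ also has the properties of Proposition \ref{interp}, so $\psi_w^\dagger$ maps $t_w^*\VV'$ into $\VV$. The root lattices are orthogonally indecomposable. By \eqref{parseval} and Lemma \ref{proj}, one of the $\psi_w$ is an isometry $\VV\cong t_w^*\VV'$. In particular $a'$ has degree $r$.

If $r\ge3$, an isometry of the stalks is, up to sign, induced by a unique bijection of the fibres. By uniqueness this bijection commutes with the monodromy. If $r=2$, the two points of a fibre correspond to the two roots. In both cases the coverings are isomorphic.
\end{proof}

\section{Irregular surfaces}

\begin{proof}[Proof of Theorem \ref{A}]
Only the sufficiency needs proof. Minimal surfaces of general type with given $(K^2,\chi)$ form a bounded family. So do their Albanese maps and the stabilizers of the Albanese images, and hence the maps $X\to A_X$. The scheme of isomorphisms between two polarized abelian schemes is finite over the base. Therefore there are a smooth scheme $S$ of finite type, an abelian scheme $\mathcal A\to S$, and two smooth projective families of surfaces over $S$, mapping to $\mathcal A$, in which every triple $(X,X',A_X\cong A_{X'})$ of the statement occurs. Here the maps to $A_X$ are taken up to translation, which does not affect the covers.

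Let $S_N\subset S$ be the set of points where there is a weak isometry of level $N$. We claim that it is Zariski closed. The objects $\Lambda$, $U$, $M_0$ and $M'_0$ are topological, so they are locally constant on $S$. Hence $H_N$ and $H'_N$ form variations of Hodge structure, polarized by the intersection form. A weak isometry is a Hodge class in the polarized variation $\Hom(H_N,H'_N)$. It lies in the local system of lattices $\Hom(M_{0,N}\otimes M'_{0,N},\ZZ)$, and its squared norm is $\dim H_N$. By the theorem of Cattani, Deligne and Kaplan \cite[Theorem 1.1]{CDK}, the integral Hodge classes of bounded norm in a polarized variation form an algebraic variety, finite over the base. Being an equivariant isometry is a locally constant condition on this variety. This proves the claim.

We saw in \S4 that $S_{N_1}\subset S_N$ if $N$ divides $N_1$. So the decreasing chain of closed sets $S_{m!}$ becomes stationary, say at $N=m!$. At the points of $S_N$ there are weak isometries of all levels, and this is all that was used in \S5.

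A surface of general type is not covered by curves of genus $\le1$. So if the Albanese maps are not surjective, the Albanese--Ueno maps satisfy the hypotheses of Corollary \ref{C}. In the other case Theorem \ref{D} applies. Thus $X$ and $X'$ are birational, and being minimal they are isomorphic.
\end{proof}

The hypothesis on the Albanese map cannot be dropped. When the Albanese image is stable under a positive-dimensional group, different summands of $P$ may be translated independently. In both examples below we use the following remark. Let $X_t\to A$ be a smooth family of surfaces over a disc. Suppose that, for each $N$, the isomorphism class of the rational Hodge structure $H^2(X_{t,N},\QQ)$ does not depend on $t$. Then the period maps have countable image, so they are constant, and parallel transport gives isometries of every level.

\begin{example}[$q=2$]\label{ex2}
Let $E$ be an elliptic curve, and let $x:D\to E$ be a double cover branched at two points. Write $x_*\QQ=\QQ\oplus\cS$. For $t\in E$, let $X_t$ be the quotient of the surface
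\[
\{x_3=x_1+x_2+t\}\subset D\times D\times D
\]
by the diagonal involution. (The quotient of the whole product is the threefold of Ein and Lazarsfeld \cite{EL}.) For general $t$ this surface is smooth and the involution acts freely on it. The map $a=(x_1,x_2):X_t\to E\times E$ is a $(\ZZ/2)^2$-cover, branched along two fibres of each of $x_1$, $x_2$ and $x_3=x_1+x_2+t$. So $K_{X_t}$ is ample. Moreover
\[
a_*\QQ=\QQ\oplus\bigoplus_{i<j}(x_i,x_j)^*(\cS\boxtimes\cS).
\]
The cohomology of $\cS$ lies in degree one, so $X_t$ is connected and $q(X_t)=2$. The three intermediate double covers are ramified, so $a$ is the Albanese map.

When $t$ varies, each summand is only translated. Hence the rational Hodge structure $H^2(X_{t,N},\QQ)$ does not change, and there are isometries of every level. On the other hand, an isomorphism $X_t\cong X_{t'}$ induces an affine automorphism of $E\times E$ matching the branch curves. For a given $t$ this leaves only countably many $t'$.
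\end{example}

\begin{example}[$q=1$]\label{ex1}
Let $f$ be a non-constant rational function on $E$. For general $t\in E$, let $X_t\to E$ be the relatively minimal model of the fibration
\[
y_1^2=u(u-1)(u-f(z)),\qquad y_2^2=u(u-1)(u-f(z+t)),\qquad z\in E .
\]
This is a non-isotrivial fibration of genus two, so $X_t$ is minimal of general type. The group $(\ZZ/2)^2$ acts on it. The three intermediate quotients are birational to a fixed non-isotrivial elliptic surface $Y\to E$, to its translate by $t$, and to a ruled surface over $E$. Thus $q(X_t)=1$, and the transcendental part of $H^2(X_{t,N},\QQ)$ is the sum of two copies of that of $Y_N$. Over a disc where the family is smooth, we get isometries of every level.

The fibres over the poles of $f(z)$ and of $f(z+t)$ are singular, so $t$ is a difference of two critical values of the Albanese map. Hence $X_t$ is isomorphic to only finitely many $X_{t'}$.
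\end{example}

\end{document}
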